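\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\def\Om{\Omega}\def\e{\epsilon}
\def\UU{\mathcal U}\def\EE{\mathcal E}\def\OO{\mathcal O}\def\YY{\mathcal Y}
\def\BB{\mathcal B}\def\CC{\mathcal C}\def\KK{\mathcal K}\def\cA{\mathcal A}
\def\sHom{\mathcal Hom}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\id}{id}\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title{Applications of the morphism of Frobenius to loop spaces}
\author{Claude}
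\date{Autonomous unpublished manuscript}

\begin{abstract}
Bott-Samelson described the Morse theory of the loop space of a compact symmetric space for the symmetric metric. We show that a scaling law visible in their answer holds for every metric. Let $M$ be a closed simply connected manifold whose mod $p$ loop space homology has polynomial growth of degree $r$, for instance a symmetric space of rank $r$. For any Finsler metric, the barcode of the length functional on $\Omega M$ is at finite bottleneck distance from $p^r$ copies of its own dilation by $p$. We deduce a Weyl law $wL^r+O(L^{r-1})$ for the homology carried by loops shorter than $L$. We also deduce that finite bars are either bounded or grow linearly, and that every non-resonant metric has quadratically many geodesics.

The proof encodes the geodesic flow in complexes over a Rees algebra of the Pontryagin ring. These behave like powers of a line bundle on a Riemann-Zariski space, so that multiplying time by $p$ agrees with pulling back by Frobenius.
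\end{abstract}
\maketitle

\section{Introduction}
Let $M$ be a closed simply connected manifold of dimension $n\geqslant2$, with a base point $o$ and a Finsler metric, possibly irreversible. Fix a prime $p$ and take coefficients in $k:=\mathbb F_p$. Let $\Om^{<L}\subset\Om M$ be the space of based loops of length less than $L$. We compare two objects: the \textit{Pontryagin ring} $R:=H_*(\Om M)$, and the \textit{barcode} $\BB$ of the persistence module $L\mapsto H_*(\Om^{<L})$, with all degrees taken together. A bar records the lengths at which a homology class is born and dies. The infinite bars correspond to a basis of $R$.

We assume throughout that \textit{$R$ has polynomial growth}. This holds for every compact homogeneous space $G/H$ and every $p$, by the fibration $\Om G\to\Om(G/H)\to H$. By F\'elix-Halperin-Thomas \cite{FHT}, $R$ is then a finite free module over a central polynomial subalgebra
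\[P=k[z_1,\ldots,z_r],\]
which we fix in Section \ref{prelim} together with a homogeneous basis $e_1=1,e_2,\ldots,e_\rho$. The integer $r\geqslant1$ is the degree of growth of $d\mapsto\dim R_{\leqslant d}$.

\vspace{0.2cm}
\noindent\textbf{Main theorem.} \textit{For every Finsler metric on $M$, the barcode $\BB$ is at finite bottleneck distance from the union of $p^r$ copies of the dilated barcode $p\BB$. That is, for some constant $C$ there is a partial matching between the two which moves endpoints by at most $C$ and includes all bars longer than $2C$.}

\begin{example}\label{symm} Let $M=G/K$ carry a symmetric metric, and let $p=2$. By Bott-Samelson \cite{BS}, up to a bounded error, $\BB$ consists of the bars $(|q|,\infty)$, where $q$ runs over the unit lattice $Q^\vee$ of a maximal torus. These $q$ index the generators of the wrapped Floer complex which Bae-Chow-Leung \cite{BCL} compare with the Floer complex of the real flag manifold. Here $r$ is the rank, and the matching comes from the $p^r$ cosets of $pQ^\vee$ in $Q^\vee$. An arbitrary metric on $G/K$ has no such lattice, and it may have exponentially many geodesics.
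\end{example}

For $y\in R$, let $c(y)$ be the infimum of the $L>0$ such that $y$ comes from $H_*(\Om^{<L})$. We have $c(yy')\leqslant c(y)+c(y')$ and $c(y+y')\leqslant\max(c(y),c(y'))$. Put $\nu(L):=\dim\{y\in R\mid c(y)<L\}$. Gromov's comparison of length with degree \cite{Gromov} determines $\nu(L)$ up to a bounded factor. Our first consequence is a Weyl law.

\begin{theorem}\label{weyl} There is $w>0$ such that $\nu(L)=wL^r+O(L^{r-1})$.
\end{theorem}

In Example \ref{symm}, $w$ is the volume of the unit $r$-ball divided by the volume of a maximal torus. The second consequence rules out intermediate growth of the finite bars.

\begin{theorem}\label{bars} Either the finite bars of $\BB$ have bounded length, or there is $\eta>0$ such that for all large $L$ the interval $[0,L]$ contains at least $\eta L^r$ bars of length at least $\eta L$.
\end{theorem}

For homogeneous $x\in P$, define the \textit{stable norm} $\|x\|:=\lim_m c(x^m)/m$.

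\begin{theorem}\label{norm} There is $C$ such that $\big|c(y)-\max_j\|x_j\|\big|\leqslant C$ for every homogeneous $y=\sum_jx_je_j$ with $x_j\in P$.
\end{theorem}

Following Hingston-Rademacher \cite{HR}, call the metric \textit{resonant} if for some $\alpha$ the difference $c(y)-\alpha\deg y$ is bounded on non-zero homogeneous classes. The next result needs no non-degeneracy assumption.

\begin{theorem}\label{growth} If the metric is not resonant, there is $\eta>0$ such that for all large $L$:
\begin{enumerate}
\item any two points are joined by at least $\eta L^2$ geodesics of length at most $L$;
\item the prime closed geodesics of length $\ell(\gamma)\leqslant L$ satisfy $\sum1/\ell(\gamma)\geqslant\eta L$. In particular, their number is not $o(L^2)$.
\end{enumerate}
\end{theorem}

\begin{example} In Example \ref{symm}, the class indexed by $q$ has degree $\mu(q)+O(1)$, where $\mu(q)=2\sum_{\alpha>0}m_\alpha|\alpha(q)|$ is a sum over the restricted roots with multiplicities. Let $\kappa$ be the ratio of the maximum to the minimum of $\mu$ on the unit sphere. Then $\kappa>1$ in rank at least two, and $\kappa=\sqrt{(m+1)/3}$ for $SU(m)$. If a Finsler norm lies between the symmetric norm and $\kappa'$ times it, with $\kappa'<\kappa$, then $c$ obeys the same bounds. The metric is therefore not resonant, and Theorem \ref{growth} applies.
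\end{example}

\begin{remark} The model for Theorems \ref{weyl} and \ref{norm} is Burago's theorem on periodic metrics \cite{Burago}, which concerns tori and homology in degree zero. See also Viterbo's homogenization \cite{Viterbo}. For $r=1$, Theorem \ref{norm} is the based form of the resonance theorem. This is due to Hingston-Rademacher \cite{HR} for spheres, and has been extended to other manifolds with singly generated cohomology \cite{COS,CDZ,A1,A2}. In rank one, uniform bounds for finite bars are proved in \cite{OAI,CDZ}. For estimates on general manifolds, which grow with the degree, see \cite{NR}. The existence of infinitely many closed geodesics in higher rank goes back to \cite{GM,Ziller}. We do not treat characteristic zero, and we do not know whether Theorem \ref{growth} holds for resonant metrics when $r\geqslant2$.
\end{remark}

Bae-Chow-Leung \cite{BCL} study $R$ by inverting central elements. Our starting point is to send central elements into valued fields instead. In Section \ref{lattice} we encode the loops of length about $t\e$, for a small fixed $\e$, in a finite free $2$-periodic complex $N_t$ over a polynomial ring $O=k[\tau,y_1,\ldots,y_r]$. After inverting $\tau$, its homology becomes $E\otimes O[1/\tau]$, with $E$ independent of $t$. Let $\YY$ be the set of valuation rings $V\supset O$ of an algebraic closure of the fraction field of $O$.

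\vspace{0.2cm}
\noindent\textbf{Key lemma.} \textit{There is $C$ such that for every $V\in\YY$ there are units $f_t\in V[1/\tau]^\times$, $t\in\mathbb N$, with the following properties.
\begin{enumerate}
\item The kernel of $H(N_t\otimes_OV)\to E\otimes V[1/\tau]$ is killed by $\tau^C$, and the image lies between $\tau^Cf_t(E\otimes V)$ and $\tau^{-C}f_t(E\otimes V)$.
\item For all $s$ and $t$, both $f_{s+t}/(f_sf_t)$ and its inverse lie in $\tau^{-C}V$.
\end{enumerate}}
\vspace{0.2cm}

The complexes $N_t$ are the stalks of a sheaf moved by the geodesic flow. The flow acts by an equivalence, so global morphism complexes do not change with $t$. We recover the stalks from these, uniformly in $t$, by showing that $P$ acts unipotently on a suitable local system. This step borrows from Guillermou-Vichery \cite{GV}, who compare stalks and global sections up to bounded error on homogeneous spaces. It also borrows the Koszul arguments of \cite{DGI,BGS}.

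By the key lemma, $N_{pt}$ and the Frobenius pull-back of $N_t$ agree on every valuation ring up to a bounded power of $\tau$. Theorems of Bhatt \cite{Bhatt} and Hochster \cite{Hochster} let us conclude the same over $O$. The factor $p^r$ is the degree of Frobenius on $\operatorname{Spec}P$. Frobenius also relates the barcodes of a Hamiltonian diffeomorphism and its $p$-th iterate, through Smith theory \cite{SZ}. That method gives inequalities and uses the rotation of free loops, which plays no role here.

\section{Basic Settings: Loop Spaces}
Sheaves are objects of unbounded derived $\infty$-categories, and all functors are derived. We write $H$ for homology. The letter $C$ denotes a constant which may change from line to line. It never depends on $t$, on $V$ or on a homology class.

\subsection{Preliminaries}\label{prelim}
The Hopf algebra $R$ has finite depth \cite{FHLT}. By \cite{FHT}, a connected cocommutative Hopf algebra over $\mathbb F_p$ of finite depth and polynomial growth is a finite module over a central sub-Hopf algebra $P$ which is a polynomial algebra. It is free over $P$ by Milnor-Moore. These properties persist when $P$ is replaced by its subalgebra of $p$-th powers. So we may assume that the generators $z_j$ have even degree. We write $\Delta x=\sum x'\otimes x''$ for the coproduct, $\chi$ for the antipode and $P^+$ for the augmentation ideal.

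Let $\cA$ be the local system of algebras $q\mapsto C_*(\Om_qM)$. The complex $\Gamma(M;\cA)$ is the algebra of endomorphisms of the identity functor of local systems, so it is an $E_2$-algebra. Its homology is the Chas-Sullivan algebra $H_{*+n}(\Lambda M)$ of the free loop space. There is a multiplicative spectral sequence
\[H^*(M)\otimes R\Rightarrow H\Gamma(M;\cA)\]
with finitely many pages. The $p$-th power of an even central element of one page is a central element of the next. After replacing $P$ again, we may therefore assume that \textit{each $z_j$ is the stalk at $o$ of a class $Z_j\in H\Gamma(M;\cA)$}. Compare \cite{BGS}. This fixes $P$.

\subsection{Local systems}
Let $\UU$ be the universal local system, whose stalk at $q$ is the complex of chains on paths from $o$ to $q$. Thus $H(\UU_o)=R$, and $\Hom(\UU,Y)=Y_o$ for every local system $Y$.

Each $Z_j$ defines an algebra map from the free associative algebra $k[z_j]$ to $\Gamma(M;\cA)$. An $E_2$-algebra is an algebra in associative algebras \cite[Theorem 5.1.2.2]{HA}, so these maps multiply to an algebra map $P\to\Gamma(M;\cA)$. In this way $\UU$ becomes a local system of dg $P$-modules. Its stalk is free on $e_1,\ldots,e_\rho$.

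Call a local system \textit{finite} if it lies in the thick subcategory generated by $k_M$. Call $Y$ \textit{unipotent} if every $z_j$ acts locally nilpotently on $H(Y_o)$ by monodromy.

\begin{lemma}\label{unip} Let $Y$ be a unipotent local system.
\begin{enumerate}
\item If $\Gamma(M;Y)=0$, then $Y=0$.
\item $H(Y_o)=\colim H(\EE_o)$, where the colimit runs over all morphisms $\EE\to Y$ in the homotopy category with $\EE$ finite.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The stalk of $\UU\otimes_Pk$ has finite-dimensional homology. Since $M$ is simply connected, Postnikov truncation shows that $\UU\otimes_Pk$ is finite. Hence the Koszul complex $\Hom_P(k,Y_o)=\Hom(\UU\otimes_Pk,Y)$ vanishes. It is obtained from $Y_o$ by taking $r$ successive fibers of maps which are locally nilpotent on homology. Such a map is invertible only on the zero complex, so $Y_o=0$.

(2) The object $k_M$ is compact among local systems. So there is a morphism $Y'\to Y$ whose cone has no global sections, with $Y'$ in the localizing subcategory generated by $k_M$. Unipotent local systems form a localizing subcategory containing $k_M$. Thus the cone is unipotent, and it vanishes by (1). In a compactly generated triangulated category, a homological functor preserving sums is the colimit of its values on compact objects over the given object \cite[Section 2]{Krause}. This gives (2).
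\end{proof}

\section{Basic Settings: Sheaf Theory}
\subsection{The geodesic flow}\label{flow}
Fix $\e>0$ with $4\e$ less than the forward and backward injectivity radii. Let $Z:=\{d(q,q')\leqslant\e\}\subset M\times M$, with projections $\pi_1,\pi_2$. Put $S:=\pi_{1*}\pi_2^*$. Restriction to the diagonal gives $\sigma:S\to\id$, which is invertible on local systems.

The functor $S$ is an equivalence, and its inverse $T$ is also given by a kernel over $k$. This is the quantization of the geodesic flow of \cite{GKS,PS}; we recall a proof in Appendix \ref{inv}. Both functors act on sheaves of modules over any dg $k$-algebra and commute with change of coefficients.

The transformations $S\sigma,\sigma S:S^2\to S$ are induced by $(q,q')\mapsto(q,q',q')$ and $(q,q')\mapsto(q,q,q')$. Sliding the middle point along the minimal geodesic shows that they are homotopic. Hence $\iota:=\sigma T:\id\to T$ satisfies $T\iota\simeq\iota T$, and the cone of $\sigma$ on $T^tG$ is $T^t$ applied to the cone of $\sigma$ on $G$.

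Since $Z$ retracts to the diagonal, $\pi_1^*\EE\simeq\pi_2^*\EE$ for every local system $\EE$. The projection formula then gives a natural isomorphism, compatible with $\sigma$:
\begin{equation}\label{twist}
\EE\otimes SG\simeq S(\EE\otimes G).
\end{equation}

Call a contractible open set $D$ \textit{small} if $\overline D\times\overline D\subset Z$. Restricting from $Z$ to $D\times\overline D$ and then to the diagonal, we see that
\begin{equation}\label{const}
\text{on a small set, $\sigma:SG\to G$ and $\iota:G\to TG$ factor through constant sheaves.}
\end{equation}

For an open set $D$, consider the space of broken geodesics
\[B_t(D):=\{(q_0,\ldots,q_t)\mid q_0\in D,\ q_t=o,\ d(q_{i-1},q_i)\leqslant\e\}.\]
The space $B_t(M)$ is a compact manifold with corners of dimension $nt$. Choose a smooth triangulation of $M$ with small open stars, transverse to all the maps $q_0:B_t(M)\to M$ on all faces. In particular, $o$ lies in an open top-dimensional simplex $U$. For an open star $D$ and the skyscraper $k_o$, we have
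\begin{equation}\label{dual}
\Hom(T^tk_D,k_o)=\Gamma(D;S^tk_o)=C^*(B_t(D)).
\end{equation}
By transversality the right side has finite-dimensional cohomology. Thus $H(T^tk_D)_o=H_*(B_t(D))$, and $\iota$ is induced by repeating the last vertex.

Call a sheaf \textit{cellular} if it is built by finitely many cones from shifts of the $k_D$, with $D$ an open star. Put $\delta:=k_U$, and let $\delta\to\UU$ be given by $1\in R$. It extends uniquely to $T^t\delta\to\UU$.

Let $\CC$ be the category of persistence modules indexed by $t\in\mathbb N$, with morphisms $\colim_a\Hom(A_\bullet,A'_{\bullet+a})$. Two modules are isomorphic in $\CC$ exactly when they are at finite interleaving distance. Put $A_t:=H_*(\Om^{<t\e})$.

\begin{lemma}\label{paths}$~$
\begin{enumerate}
\item The module $t\mapsto H(T^t\delta)_o$ is isomorphic to $A$ in $\CC$, compatibly with the maps to $R$.
\item For any sequence $G_0\to G_1\to\cdots$, the sheaf $\colim_aT^aG_a$ is a local system, and $\Hom(G,-)$ commutes with this colimit when $G$ is cellular. Moreover, $\colim_aT^a\delta=\UU$.
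\end{enumerate}
\end{lemma}
\begin{proof}
(1) Marking a loop at multiples of $\e$ in arc length, and repeating $o$ at the end, gives $\Om^{<t\e}\to B_t(U)$. Joining $o$ to $q_0$ inside $U$ and then following the broken geodesic gives $B_t(U)\to\Om^{<t\e+C}$. One composite is homotopic to the inclusion by replacing arcs with chords. For the other, interpolate linearly between two markings of the same path. For a local system $Y$, the isomorphism $S^tY\simeq Y$ is parallel transport along broken geodesics. This gives the compatibility with the maps to $R$.

(2) By \eqref{const}, on a small set the sequence interleaves with a sequence of constant sheaves. This proves the first assertion, and the second for $G=k_D$, hence for all cellular $G$. Finally, $\Hom(T^a\delta,Y)=\Hom(\delta,S^aY)=Y_o$ for every local system $Y$. So $\colim T^a\delta$ has the universal property of $\UU$.
\end{proof}

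\subsection{A lattice and the complexes $N_t$}\label{lattice}
Let $\OO:=k[\tau,\tau z_1,\ldots,\tau z_r]$, where $\deg\tau=0$. The exponent of $\tau$ defines a second grading, called \textit{weight}. We have $\OO[1/\tau]=P[\tau^{\pm1}]$.

The local system $\UU[\tau^{\pm1}]$ has finite free stalks. So it is built by finitely many cones from shifts of the sheaves $k_D\otimes\OO[1/\tau]$. Clear denominators in the attaching maps, one at a time. We obtain a weight-graded sheaf $F$ of $\OO$-modules, built in the same way from shifts of the $k_D\otimes\OO$, with
\[F[1/\tau]\simeq\UU[\tau^{\pm1}].\]
Its weight pieces $F_s$ are cellular, and their colimit along $\tau$ is $\UU$.

Adjoin an invertible variable $u$ of degree $2$ and weight $0$. Then $\OO[u^{\pm1}]=O[u^{\pm1}]$, where
\[O:=k[\tau,y_1,\ldots,y_r],\qquad y_j:=\tau z_ju^{-\deg z_j/2},\]
is an ordinary polynomial ring in degree zero. By a \textit{complex over} an $O$-algebra $B$ we mean a dg $B[u^{\pm1}]$-module. Put $F_B:=F\otimes_\OO B[u^{\pm1}]$ and
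\[N_t:=(T^tF_O)_o .\]
By \eqref{dual}, $N_t$ is a finite free complex over $O$. Let $E$ be the free $k[u^{\pm1}]$-module on the $e_j$. The maps $\iota$ identify $H(N_t[1/\tau])$ with $E\otimes O[1/\tau]=R[\tau^{\pm1},u^{\pm1}]$. Let $I_t$ be the image of $H(N_t)$ in this module. For a weight-graded complex $X$ over $O$, let $\overline H(X)_s$ be the weight $s$ part of $H_0(X)\oplus H_1(X)$. Thus $\overline H(N_t)_s=H(T^tF_s)_o$.

\begin{proposition}\label{dict}$~$
\begin{enumerate}
\item The modules $t\mapsto\overline H(N_t)_s$, with transition maps $\tau$ as $s\to\infty$, form an ind-object of $\CC$ which is isomorphic to $A$.
\item There is $s_0$ such that $c(y)<t\e$ implies $\tau^{s_0}y\in I_t$. For each $s$ there is $C_s$ such that $\tau^sy\in I_t$ implies $c(y)\leqslant t\e+C_s$.
\end{enumerate}
\end{proposition}
\begin{proof}
The map $\delta\to\UU$ lifts to $\alpha:\delta\to F_{s_0}$ for some $s_0$. By Lemma \ref{paths}(2), each $F_s\to\UU$ lifts to $\beta_s:F_s\to T^{a(s)}\delta$. By the same lemma, two maps from a cellular sheaf to $T^a\delta$ or to $T^aF_s$ which agree in $\UU$ become equal after increasing $a$ and $s$. So, up to $\iota$ and $\tau$, the $\beta_s$ are compatible with each other and inverse to $\alpha$. None of these choices involves $t$. Now apply $T^t$, take stalks, and use Lemma \ref{paths}(1).
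\end{proof}

\section{Proof of the main theorem}
\subsection{Analysis of the morphism complexes}
To obtain uniform constants we work with sequences. For a sequence $(X_i)$ of modules, complexes or sheaves over $k[\tau]$, put
\[[X_i]:=\Big(\prod_iX_i\Big)[1/\tau].\]
Fix $O$-algebras $B_i$. A sequence $G=(G_i)$ of sheaves of complexes over the $B_i$ is \textit{tame} if there is $C$ such that, for all $i$, the map $\tau^C:G_i\to G_i$ factors through a constant sheaf on every small set.

\begin{lemma}\label{tame} For any $t_i\in\mathbb N$, the sequence $(T^{t_i}F_{B_i})$ is tame.
\end{lemma}
\begin{proof}
Let $D$ be small. The forward $\e$-neighbourhood of $\overline D$ lies in a union $D'$ of open stars contained in a ball. On $D'$, the sheaf $F$ and the constant sheaf with value $F_o$ are finite cell objects which become isomorphic after inverting $\tau$. So there are maps between them whose composites are a power of $\tau$. As $\sigma$ is invertible on constant sheaves, a power of $\tau$ kills the cone of $\sigma:SF\to F$ on $D$.

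An endomorphism which vanishes on each of $m$ open sets covering $M$ has zero $m$-th power. So some $\tau^C$ kills this cone globally. By Section \ref{flow}, the same $\tau^C$ kills the cone of $\sigma$ on $T^tF_B$ for all $t$ and $B$. Hence $\tau^C$ factors through $\sigma$, and \eqref{const} applies.
\end{proof}

For tame $G$ and $G'$, put $W(G,G'):=[\sHom(G_i,G'_i)]$, with morphisms linear over $B_i[u^{\pm1}]$.

\begin{lemma}\label{W} $W(G,G')$ is a local system with stalk $[\Hom(G_{i,o},G'_{i,o})]$. For every finite local system $\EE$,
\[\Hom(\EE,W(G,G'))=[\Hom(\EE\otimes G_i,G'_i)].\]
\end{lemma}
\begin{proof}
On a contractible manifold, constant sheaves are closed under products, internal Hom and retracts. On a small set, $W(G,G')$ is thus a retract of a constant sheaf, hence constant. For a small $D\ni o$, the map $\Hom_D(G_i,G'_i)\to\Hom(G_{i,o},G'_{i,o})$ is natural, and it is invertible for constant sheaves. So its cone is killed by $\tau^{2C}$, which identifies the stalk. The last formula holds for $\EE=k_M$ because $\Gamma(M;-)$ commutes with products and, $M$ being compact, with filtered colimits. It follows for all finite $\EE$.
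\end{proof}

\begin{lemma}\label{central} If $G=(T^{t_i}F_{B_i})$ and $G'=(T^{t'_i}F_{B_i})$, then $W(G,G')$ is unipotent.
\end{lemma}
\begin{proof}
Regard the stalks $G_o$ as a sequence of constant sheaves. Define
\[m_G:R\to[H\End(G_{i,o})],\qquad m_G(x):=x\cdot\id,\]
using the monodromy of $W(G_o,G)$. Composition gives pairings of the local systems $W$, and these are $R$-equivariant. It follows that $m_G$ is multiplicative, and that
\[m_{G'}(x)\,\phi=\sum(x'\cdot\phi)\,m_G(x'')\]
for $x\in P$ and $\phi\in HW(G,G')_o$. Equivalently,
\begin{equation}\label{conj}
x\cdot\phi=\sum m_{G'}(x')\,\phi\,m_G(\chi x'').
\end{equation}

The algebra $P\subset\OO[1/\tau]$ also acts by scalars. \textit{We claim that $m_G(z_j)-z_j$ is nilpotent.} Granting this, let $P\otimes P\otimes P$ act on $HW(G,G')_o$ through $m_{G'}$, through $m_G$ and by scalars. By the claim, the kernel of the multiplication map to $P$ acts nilpotently. For $x\in P^+$ this kernel contains $\sum x'\otimes\chi x''\otimes1$. So \eqref{conj} proves the lemma.

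By change of coefficients, it suffices to prove the claim when all $B_i=O$. As in Lemma \ref{W}, the sheaf $[\sHom(\mathrm{pr}_1^*G_i,\mathrm{pr}_2^*G_i)]$ is a local system on $M\times M$. It restricts to $W(G,G)$ on the diagonal and to $W(G_o,G)$ on $o\times M$. Transporting the identity section along paths in the second factor gives a morphism $\cA\to W(G,G)$ which induces $m_G$ at $o$. The image of $Z_j$ is a class
\[\zeta\in[H\End(T^{t_i}F_O)]\simeq[H\End(F_O)]\]
with stalk $m_G(z_j)$. Here we used that $T$ is an equivalence.

The module $H\End(F_O)$ is finitely generated over $O[u^{\pm1}]$, so its $\tau$-torsion is bounded. Therefore the map
\[[H\End(F_O)]\to\prod_iH\End(F_O[1/\tau])\]
is injective. Each component of the image of $\zeta-z_j$ is an endomorphism of $\UU[\tau^{\pm1},u^{\pm1}]$. It vanishes on the homology of the stalk, because monodromy by $z_j$ is multiplication by $z_j$ on $R$. The stalk is free, so the endomorphism vanishes on every small set. Its $m$-th power is then zero, where $m$ is the size of a cover by small sets. Hence $(\zeta-z_j)^m=0$, and the claim follows by taking stalks.
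\end{proof}

\begin{definition} Let $B$ be $O$ or an element of $\YY$. Let $X$ be a finite free complex over $B$ with an identification $H(X[1/\tau])=E'\otimes B[1/\tau]$, where $E'$ is finite free over $k[u^{\pm1}]$. Let $f\in B[1/\tau]^\times$. We say that $X$ has \textit{size} $(f,C)$ if $\tau^C$ kills the kernel of $H(X)\to H(X[1/\tau])$, and the image lies between $\tau^Cf(E'\otimes B)$ and $\tau^{-C}f(E'\otimes B)$.
\end{definition}

\begin{proof}[Proof of the key lemma]
Write $N_{t,V}:=N_t\otimes_OV$. Take any sequence $(s_i,t_i,V_i)$, and put
\[W:=W(T^{t_i}F_{V_i},T^{s_i+t_i}F_{V_i}),\qquad W':=W(F_{V_i},T^{s_i}F_{V_i}).\]
Both map to $W^\infty:=\prod_i\sHom(F_{V_i}[1/\tau],F_{V_i}[1/\tau])$. By Lemma \ref{W} and \eqref{twist}, the equivalences $S^{t_i}$ give $\Hom(\EE,W)\simeq\Hom(\EE,W')$, naturally in finite $\EE$. Since \eqref{twist} is compatible with $\sigma$, this isomorphism commutes with the maps to $\Hom(\EE,W^\infty)$. Lemmas \ref{central} and \ref{unip}(2) now give an isomorphism
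\begin{equation}\label{compare}
[H\Hom(N_{t_i,V_i},N_{s_i+t_i,V_i})]\simeq[H\Hom(N_{0,V_i},N_{s_i,V_i})]
\end{equation}
which commutes with the maps to $\prod_i\End(E)\otimes V_i[1/\tau]$.

Let $J(t,t')$ be the image of $H\Hom(N_{t,V},N_{t',V})$ in $\End(E)\otimes V[1/\tau]$. We obtain a single $C$ such that, for all $s,t,V$:
\begin{enumerate}
\item[(a)] $\tau^CJ(t,s+t)\subset J(0,s)$ and $\tau^CJ(0,s)\subset J(t,s+t)$;
\item[(b)] $\tau^C$ kills the kernel of $H\End(N_{t,V})\to J(t,t)$.
\end{enumerate}
Indeed, a sequence of elements violating (a) for $C=1,2,\ldots$ would contradict \eqref{compare}. For (b), note that there are maps between $N_0$ and $E\otimes O$ whose composites are a power of $\tau$. So when all $s_i=0$, the right side of \eqref{compare} injects into the product. The left side then injects as well, which gives (b).

By Smith normal form, a finite free complex over $V$ is the sum of a free module with zero differential and of shifted cones of non-zero elements $a\in V$. The identity of such a cone has annihilator $(a)$. So (b) shows that each $a$ occurring in $N_{t,V}$ divides $\tau^C$. The free summand maps isomorphically to a lattice $I_{t,V}\subset E\otimes V[1/\tau]$, and $J(t,t')=\Hom(I_{t,V},I_{t',V})$.

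Let $f_t$ generate the fractional ideal spanned by the coordinates of elements of $I_{t,V}$. By (a) with $s=0$, this lattice is stable under $\tau^C\End(E)$. Hence it lies between $\tau^Cf_t(E\otimes V)$ and $f_t(E\otimes V)$. This proves (1). Up to bounded powers of $\tau$, we now have $J(t,s+t)=(f_{s+t}/f_t)\End(E)\otimes V$ and $J(0,s)=f_s\End(E)\otimes V$. So (a) proves (2).
\end{proof}

\subsection{Descent from valuation rings}
Give $\YY$ the Zariski topology and the structure sheaf whose stalk at $V$ is $V$. Its ring of global sections is the absolute integral closure $O^+$. We use three facts.
\begin{enumerate}
\item[(i)] $\YY$ is a spectral space of Krull dimension at most $r+1$. So the cohomology of every abelian sheaf on it vanishes above degree $r+1$ \cite{Scheiderer}.
\item[(ii)] $H^i(\YY;\OO_\YY)=0$ for $i>0$. Indeed, $\YY$ is the limit of the alterations $Y\to\operatorname{Spec}O$ with function field inside the chosen algebraic closure. For $Y$ proper over a noetherian affine $\mathbb F_p$-scheme, a finite surjective cover kills $H^{>0}(Y;\OO_Y)$ \cite[Corollary 3.5]{Bhatt}.
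\item[(iii)] $O$ is an $O$-module summand of each of its finite extensions, being regular of characteristic $p$ \cite{Hochster}.
\end{enumerate}

\begin{lemma}\label{descent} Let $X$ be a finite free complex over $O$ with $H(X[1/\tau])=E'\otimes O[1/\tau]$. If $X\otimes_OV$ has size $(1,C)$ for every $V\in\YY$, then $X$ has size $(1,C')$, where $C'$ depends only on $C$ and $r$.
\end{lemma}
\begin{proof}
Let $\mathcal H$ be the homology sheaf of $X\otimes_O\OO_\YY$. By hypothesis, multiplication by $\tau^C$ defines a map $\mathcal H\to E'\otimes\OO_\YY$ whose kernel and cokernel are killed by $\tau^{2C}$. By (ii), $\tau^{4C}$ kills $H^i(\YY;\mathcal H)$ for $i>0$. It also kills the kernel and cokernel of $H^0(\YY;\mathcal H)\to E'\otimes O^+$.

By (i) and (ii), there is a spectral sequence with at most $r+2$ columns from $H^*(\YY;\mathcal H)$ to $H(X\otimes_OO^+)$. This proves the required bounds over $O^+$. By (iii), $H(X)$ injects into $H(X\otimes_OO^+)$, which bounds the kernel over $O$. The upper bound for the image descends because $O^+\cap O[1/\tau]=O$. Finally, for $e\in E'$, a cycle representing $\tau^{C'}e$ is defined over a finite extension of $O$. A retraction onto $O$ turns it into such a cycle in $X$.
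\end{proof}

Let $\Phi$ be the Frobenius of $O$, extended to $O[u^{\pm1}]$ by fixing $u$. The pull-back $\Phi^*N_t$ is obtained by applying $\Phi$ to the matrix of the differential and multiplying the weights of the generators by $p$. We have $H(\Phi^*N_t[1/\tau])=E\otimes O[1/\tau]$.

\begin{proposition}\label{frob} There are $C$ and morphisms of degree $0$ and weight $C$,
\[\phi_t:\Phi^*N_t\to N_{pt},\qquad\psi_t:N_{pt}\to\Phi^*N_t,\]
which induce $\tau^C$ on $E\otimes O[1/\tau]$. Up to homotopy, they commute with the maps from time $t$ to time $t+1$, and both composites equal $\tau^{2C}$.
\end{proposition}
\begin{proof}
Work first over $V\in\YY$. If $X$ and $X'$ have sizes $(f,C)$ and $(f',C)$, then Smith normal form shows that $\Hom(X,X')$ has size $(f'/f,2C)$. It also shows that the Frobenius pull-back of $X$ has size $(f^p,pC)$. Note that $f_1$ is bounded above and below by fixed powers of $\tau$, since there are maps between $N_1$ and $E\otimes O$ whose composites are a power of $\tau$. By the key lemma, the four complexes
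\[\Phi^*N_t,\quad\Phi^*N_{t+1},\quad N_{pt},\quad N_{p(t+1)}\]
therefore all have size $(f_t^p,C)$ over $V$.

By Lemma \ref{descent}, the complex of morphisms between any two of them has size $(1,C)$ over $O$. So $\tau^C\id_E$ lifts in both directions, and we take the homogeneous components of the lifts. Each required identity holds after inverting $\tau$. Its failure is thus a torsion class, killed by a power of $\tau$ independent of $t$. Multiply all the lifts by this power.
\end{proof}

\subsection{The final step}
\begin{proof}[Proof of the main theorem]
Through $\Phi$, the ring $O$ is free over itself on the monomials $\tau^iy^J$ with all exponents less than $p$. Hence
\[\overline H(\Phi^*N_t)_s=\bigoplus_{J\in\{0,\ldots,p-1\}^r}\overline H(N_t)_{\lfloor(s-|J|)/p\rfloor},\]
naturally in $t$. Multiplication by $\tau$ on the left acts on each summand as the identity or as $\tau$, according to whether the index stays the same or increases. By Proposition \ref{dict}(1), the resulting ind-object of $\CC$ is $A^{\oplus p^r}$. Likewise, the ind-object formed by the modules $t\mapsto\overline H(N_{pt})_s$ is $t\mapsto A_{pt}$.

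Proposition \ref{frob} says that these two ind-objects are isomorphic. So $H_*(\Om^{<L})$ and $H_*(\Om^{<L/p})^{\oplus p^r}$ are at finite interleaving distance. Their structure maps have finite rank, by finite-dimensional approximation. For such modules, the bottleneck distance is at most the interleaving distance \cite{CSGO}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bars}]
Let $C$ be as in the main theorem. Suppose that a finite bar has length $\ell>2C$ and right endpoint $b$. Its $p^r$ dilated copies are matched with distinct bars of $\BB$, which satisfy
\[\ell'-2C\geqslant p(\ell-2C),\qquad b'+C\leqslant p(b+C).\]
Iterating $j$ times gives $p^{jr}$ distinct bars of length at least $p^j(\ell-2C)$ inside $[0,p^j(b+C)]$. Given $L$, take the largest $j$ with $p^j(b+C)\leqslant L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{norm}]
We saw that $\End(N_t)$ has size $(1,C)$. So $I_t$ is stable under $\tau^C\End(E)$. If $c(y)<t\e$, then $\tau^{s_0}y\in I_t$, and hence $\tau^{s_0+C}x_j\in I_t$. Proposition \ref{dict}(2) gives $c(x_j)\leqslant t\e+C$. Together with subadditivity, this yields
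\begin{equation}\label{coord}
\big|c(y)-\max_jc(x_j)\big|\leqslant C.
\end{equation}

Now let $x\in P$ be homogeneous with $c(x^p)<pt\e$, and put $\bar x:=xu^{-\deg x/2}\in O[1/\tau]$. Applying $\psi_t$ shows that $(\tau^C\bar x)^p\in\Phi^*I_t$. As $\Phi$ is faithfully flat, $\tau^C\bar x\in I_t$. So $c(x)\leqslant t\e+C$. We have shown that $c(x)\leqslant c(x^p)/p+C$ for all such $x$. Iterating gives $\|x\|\leqslant c(x)\leqslant\|x\|+2C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{weyl}]
Put $P_m:=\{x\in P\mid c(x)\leqslant m\}$. We have $P_mP_l\subset P_{m+l}$, and $P_m$ contains $1,z_1,\ldots,z_r$ for large $m$. Since $\dim B_t(U)=nt$, its elements have degree $O(m)$. So the $P_m$ form a graded linear series on $\mathbb P^r$ which defines birational maps for large $m$. For such a series, $\dim P_m/m^r$ converges to a positive limit; apply \cite[Theorem 2.13]{LM} after extending scalars. By \eqref{coord}, $\nu(L)/L^r$ converges to some $w>0$.

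The main theorem gives $p^r\nu(L-C)\leqslant\nu(pL)\leqslant p^r\nu(L+C)$. With $a:=pC/(p-1)$, induction on $j$ gives
\[p^{jr}\nu(L-a)\leqslant\nu(p^jL-a)\leqslant\nu(p^jL+a)\leqslant p^{jr}\nu(L+a).\]
Divide by $p^{jr}$ and let $j\to\infty$. We get $\nu(L-a)\leqslant wL^r\leqslant\nu(L+a)$. Thus $w(L-a)^r\leqslant\nu(L)\leqslant w(L+a)^r$ for $L>a$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{growth}]
If $\|x\|/\deg x$ were constant on non-zero homogeneous $x\in P^+$, the metric would be resonant by Theorem \ref{norm}. After taking powers, we therefore find non-zero $a,b\in P$ of the same degree $d>0$ with $\|a\|<\|b\|$. The function $(i,j)\mapsto\|a^ib^j\|$ is homogeneous and subadditive. So $g(j/m):=\|a^{m-j}b^j\|/m$ is a convex function on $[0,1]\cap\mathbb Q$.

Let $l>d$ and $m$ be powers of $p$, and choose $\xi\in H^{md}(\Om M)$ with $\xi(a^m)=1$. The coproduct of $b^{lm}$ is a sum of tensor products of $lm$-th powers, so it has no factor of degree between $1$ and $md$. Hence $\xi\cap(a^mb^{lm})=b^{lm}$. Cap products do not increase $c$. Letting $m\to\infty$ gives $\|ab^l\|\geqslant l\|b\|$.

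For large $l$ and $\theta:=l/(l+1)$, it follows that
\[g(\theta)>\tfrac12(\|a\|+\|b\|)\geqslant g(\tfrac12).\]
By convexity, the slope of $g$ on $[\theta,1]$ has a positive lower bound. The points
\[(md,\ \|a^{m-j}b^j\|),\qquad m\geqslant1,\quad\theta m\leqslant j\leqslant m,\]
are thus uniformly separated in the plane. At least $\eta L^2$ of them have second coordinate at most $L$.

By Theorem \ref{norm}, each is within bounded distance of $(\deg y,c(y))$ for a non-zero homogeneous $y$. Changing the endpoints of the paths changes $c$ by a bounded amount. By Morse theory, each of our points is therefore within bounded distance of the pair (index, length) of a geodesic joining any two given points. By Lemma \ref{closed}, the same is true with a closed geodesic. One geodesic can serve only boundedly many of the points. This proves (1). It also proves (2), since a prime closed geodesic $\gamma$ has at most $L/\ell(\gamma)$ iterates of length at most $L$.
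\end{proof}

\appendix
\section{Some technical lemmas}
\subsection{Invertibility}\label{inv}
The functor $S$ is convolution with $K:=k_Z$. Let $K'$ be the transpose of $k_{\mathring Z}[n]$. Off the zero section, the microsupports of $k_Z$ and $k_{\mathring Z}$ are the two opposite halves of the conormal bundle of $\partial Z$. By the first variation formula, up to signs, each half is the graph of the time-$\e$ geodesic flow on non-zero covectors.

The estimates for tensor products and proper direct images \cite[Section 5.4]{KS} then show that $K\circ K'$ and $K'\circ K$ have microsupport in the union of the zero section and the conormal bundle of the diagonal. So they are locally constant off the diagonal. They vanish far from the diagonal, and its complement is connected. Hence they are local systems supported on it. Their stalks there are $\Gamma_c(\text{open ball};k)[n]=k$. Since $M$ is simply connected, both kernels are the identity.

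\subsection{From based loops to closed geodesics}
\begin{lemma}\label{closed} There is $C$ such that, for every non-zero homogeneous $y\in R$, some closed geodesic, possibly constant or iterated, has length within $C$ of $c(y)$ and index within $C$ of $\deg y$.
\end{lemma}
\begin{proof}
Otherwise choose $y_i$, with $L_i:=c(y_i)$ and $d_i:=\deg y_i$, for which the statement fails with $C=2i$. For a real sequence $\lambda=(\lambda_i)$ and open stars $D,D'$, let $X_{i,a}$ be the space of paths from $D$ to $D'$ of length less than $\lambda_i+a$. Put
\[\KK_\lambda(D,D'):=\colim_{a\to\infty}\Big(\prod_iC_{*+d_i}(X_{i,a})\Big/\bigoplus_iC_{*+d_i}(X_{i,a})\Big).\]
A star contracts along paths of bounded length, so inclusions of stars induce quasi-isomorphisms. Thus $\KK_\lambda$ is a local system on $M\times M$. Concatenating a class of the stalk with paths of bounded length defines a morphism from the universal local system, in either variable. So the two monodromy actions are left and right concatenation, one of them through $\chi$.

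Let $\KK^\Delta_\lambda$ be the restriction to the diagonal. On a star it can be computed using closed paths. The cover by stars is finite, so $H_*(M;\KK_\lambda^\Delta)$ is given by the displayed formula with $X_{i,a}$ replaced by the space of free loops of length less than $\lambda_i+a$.

Every $x\in P$ lifts to $H_{*+n}(\Lambda M)$, and the lift is represented by loops of length less than some $C_x$. Insert these loops at a point which slides along a given based loop. This is the homotopy of Chas-Sullivan \cite{CS}. It shows that $xv=vx$ in $H_*(\Om^{<L+C_x})$ for all $v\in H_*(\Om^{<L})$. Hence $x\in P^+$ acts on the homology of the stalk of $\KK^\Delta_\lambda$ by $v\mapsto\sum x'v\,\chi x''=0$. So $\KK^\Delta_\lambda$ is unipotent.

Consider the cone $Y$ of $\KK^\Delta_{(L_i-i)}\to\KK^\Delta_{(L_i)}$. The relative homology of two sublevel sets of $\Lambda M$ vanishes in degree $j$ unless there is a closed geodesic between the two levels with index in $[j-2n,j]$. By the choice of the $y_i$, we get $H_*(M;Y)=0$. Poincar\'e duality and Lemma \ref{unip}(1) give $Y=0$.

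Represent $y_i$ in $\Om^{<L_i+1}$. The resulting class in the stalk of $\KK^\Delta_{(L_i)}$ comes from $\KK^\Delta_{(L_i-i)}$. So for some $a$ and all large $i$ we have $c(y_i)\leqslant L_i-i+a$, a contradiction.
\end{proof}

\end{document}
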